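\documentclass[11pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
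\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pitop}{\pi_1^{\mathrm{top}}}

\title[Absolute anabelian geometry of polycurves]{Absolute anabelian geometry of hyperbolic polycurves: local fields and towers of fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the absolute form of Grothendieck's anabelian conjecture for hyperbolic polycurves of every dimension over $p$-adic local fields: each isomorphism of \'etale fundamental groups comes from a unique isomorphism of schemes. We also prove the relative conjecture in every dimension over generalised sub-$p$-adic fields, together with its pro-$p$ form under the usual exactness condition. Only one of the two varieties needs to be a polycurve; the other can be any aspherical variety of the same dimension. These results rest on a geometric theorem: a tower of fibrations by hyperbolic curves can be recovered from the corresponding series of subgroups of the profinite fundamental group.
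\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper a \emph{variety} is a smooth, quasi-projective, geometrically connected scheme over a field that can be embedded in $\CC$, and $\pi_1$ is the \'etale fundamental group. A \emph{local field} is a finite extension of $\Q_p$ for some prime $p$. A \emph{hyperbolic curve} over a scheme $B$ is obtained from a smooth proper family of connected curves of genus $g$ by removing a divisor that is finite \'etale of degree $r$ over $B$, where $2g-2+r>0$. A variety $Y$ over $k$ is a \emph{hyperbolic polycurve} if it admits a \emph{tower}
\begin{equation}\label{eq:tower}
Y=Y_n\longrightarrow Y_{n-1}\longrightarrow\cdots\longrightarrow Y_0=\Spec k
\end{equation}
in which each arrow is a hyperbolic curve. These are the elementary anabelian varieties of Grothendieck's letter to Faltings \cite{Gro97}. Our subject is the following problem.

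\begin{question}\label{q:main}
Let $X$ and $Y$ be hyperbolic polycurves of positive dimension over two local fields.
\begin{itemize}
\item If $\pi_1(X)\cong\pi_1(Y)$ as profinite groups, are $X$ and $Y$ isomorphic schemes?
\item Does every isomorphism $\pi_1(X)\to\pi_1(Y)$ come from one of schemes?
\end{itemize}
\end{question}

This is the \emph{absolute} Grothendieck conjecture over local fields. In the \emph{relative} conjecture one fixes the base field $k$ and only considers isomorphisms over its absolute Galois group $G_k$. The difference is serious, because a local field is not determined by its absolute Galois group \cite{JR79}.

Over sub-$p$-adic fields, the relative conjecture was proved by Mochizuki in dimension at most two \cite{Moc99}, by Hoshi in dimension at most four \cite{Hos14}, and recently by Carlson in all dimensions \cite{Car26}. See \cite{Tam97,SS16} for earlier and related results over finitely generated fields. The absolute conjecture for curves was settled only in 2023, by Mochizuki and Tsujimura \cite{MTs23}. In higher dimensions it was known, as far as we are aware, only for special classes, such as configuration spaces of curves \cite{MTs23} and the polycurves treated in \cite{Hos22}. Our first theorem answers Question~\ref{q:main} in full. We call a variety \emph{aspherical} if it is an \'etale $K(\pi,1)$; every hyperbolic polycurve is aspherical.

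\begin{thmx}\label{thm:A}
Let $Y$ be a hyperbolic polycurve of dimension $n\geq1$ over a local field, and let $X$ be an aspherical variety of dimension at most $n$ over a possibly different local field. Then the natural map
\[
\Isom(X,Y)\longrightarrow \Isom\bigl(\pi_1(X),\pi_1(Y)\bigr)/\Inn(\pi_1(Y))
\]
is bijective. In particular, this holds for any two hyperbolic polycurves of positive dimension over local fields.
\end{thmx}

Neither hypothesis on $X$ can be dropped. Indeed, $Y\times\mathbb{A}^1$ has the same fundamental group as $Y$, and so does the blow-up of $Y$ at a closed point.

\subsection*{Larger fields and smaller groups}

The same method settles two forms of the relative conjecture that are not covered by \cite{Car26}. A field is \emph{generalised sub-$p$-adic} if it embeds in a finitely generated extension of the completion of $\Q_p^{\mathrm{ur}}$. An example is the field generated over $\Q$ by all roots of unity of order prime to $p$.

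Fix a nonempty set of primes $\Sigma$. For a variety $X$ over $k$, put $\overline X=X_{\bar k}$, let $\Delta_X$ be the maximal pro-$\Sigma$ quotient of $\pi_1(\overline X)$, and let $\Pi_X$ be the corresponding quotient of $\pi_1(X)$. Thus there is an exact sequence
\[
1\longrightarrow\Delta_X\longrightarrow\Pi_X\longrightarrow G_k\longrightarrow1 .
\]

\begin{defn}
A variety $X$ is \emph{$\Sigma$-aspherical} if $H^i(\Delta_X,M)\to H^i(\overline X,M)$ is bijective for all $i$ and all finite $\Delta_X$-modules $M$ whose order is a product of primes in $\Sigma$. The tower \eqref{eq:tower} is \emph{$\Sigma$-exact} if, for each $i$, a geometric fibre $C$ of $Y_i\to Y_{i-1}$ induces an injection $\Delta_C\to\Delta_{Y_i}$. A polycurve is $\Sigma$-exact if it has such a tower.
\end{defn}

When $\Sigma$ contains all primes, every tower is $\Sigma$-exact and $\Sigma$-aspherical means aspherical. For any $\Sigma$, a $\Sigma$-exact polycurve is $\Sigma$-aspherical.

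\begin{thmx}\label{thm:B}
Let $k$ be a generalised sub-$p$-adic field with $p\in\Sigma$. Let $Y$ be a $\Sigma$-exact hyperbolic polycurve over $k$, and let $X$ be a $\Sigma$-aspherical variety over $k$ with $\dim X\leq\dim Y$. Then the natural map
\[
\Isom_k(X,Y)\longrightarrow\Isom_{G_k}(\Pi_X,\Pi_Y)/\Delta_Y
\]
is bijective, where $\Delta_Y$ acts by conjugation. In particular, this holds for any two $\Sigma$-exact hyperbolic polycurves over $k$.
\end{thmx}

For two curves this is a theorem of Mochizuki \cite{Moc03}, which we use. Hoshi extended it to polycurves whose towers satisfy a numerical condition \cite{Hos20}. For $\Sigma=\{p\}$ and sub-$p$-adic $k$, Sawada treated polycurves of dimension at most four, under an exactness condition that implies ours \cite{Saw18}. Nagamachi showed that the pro-$p$ statement is false without some such condition \cite{Nag24}. Finally, Carlson's results also allow an aspherical source when both varieties are proper and $k$ is sub-$p$-adic \cite{Car26}.

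\subsection*{Towers}

The proofs in \cite{Hos14,Saw18,Car26} rely on Mochizuki's theorem on open homomorphisms \cite{Moc99} to turn $\Pi_X\to\Pi_{Y_1}$ into a morphism. That step requires the two base fields to have been identified already. We build the whole tower on $X$ before using any arithmetic. A \emph{curve group} is a group isomorphic to $\Delta_C$ for some hyperbolic curve $C$.

\begin{thmx}\label{thm:C}
Let $X$ be a $\Sigma$-aspherical variety over $k$, and let
\[
\Delta_X=N_0\supset N_1\supset\cdots\supset N_n=1
\]
be closed normal subgroups of $\Pi_X$ such that each $N_i/N_{i+1}$ is a curve group. Then there are a $\Sigma$-exact tower $X_n\to\cdots\to X_0=\Spec k$ and a dominant morphism $f:X\to X_n$ such that each map $\Pi_X\to\Pi_{X_i}$ is surjective with kernel $N_i$. If $\dim X\leq n$, or if $X$ is proper, then $f$ is an isomorphism.
\end{thmx}

Here $k$ may be algebraically closed. In particular, we obtain a topological characterisation of polycurves.

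\begin{corollary}\label{cor:top}
A complex variety $X$ of dimension $n$ is a hyperbolic polycurve if and only if $X(\CC)$ has contractible universal cover and $\pitop(X)$ has a series of normal subgroups with $n$ factors, each isomorphic to the topological fundamental group of a hyperbolic curve.
\end{corollary}

For compact surfaces, the corollary goes back to Kapovich, Kotschick and Hillman \cite{Kap98,Kot99,Hil00}. A conditional profinite version for surfaces appears in \cite[\S8]{HLPSV}.

The idea behind Theorem~\ref{thm:C} comes from the work of Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite[Thm.~C]{HLPSV}. They show that the profinite completion of a K\"ahler group sees all fibrations over hyperbolic orbifolds. A surjection onto a profinite surface group need not respect the discrete groups, but its dense image is still large enough to force a fibration. The fibre group is finitely generated and normal, and therefore dies in the surface group. We run this argument for quasi-projective varieties, with Arapura's theorem on jump loci in the place of the theorem of Napier and Ramachandran used there. Suciu \cite{Suc26} has also used jump loci to revisit \cite{HLPSV}. Related results are a pro-$\ell$ Siu--Beauville theorem for projective varieties \cite{vDdB21} and Catanese's theorem for discrete groups \cite{Cat03}.

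The main new difficulty is to repeat the argument on the fibre, which is not known to be aspherical and whose fundamental group is unknown. We do so by isolating a weaker cohomological property that passes from a variety to its generic fibre.

\subsection*{The base field}

The passage from the absolute to the relative conjecture needs only one fibration, so it applies well beyond polycurves.

\begin{thmx}\label{thm:D}
Let $X$ and $Y$ be varieties over local fields $k$ and $k'$. Suppose that some connected finite \'etale cover of $\overline Y$ has a nonconstant morphism to a hyperbolic curve. Then every isomorphism $\pi_1(X)\to\pi_1(Y)$ lies over an isomorphism $G_k\to G_{k'}$ that is induced by a field isomorphism $\bar k\to\bar k'$ taking $k$ onto $k'$.
\end{thmx}

Theorems~\ref{thm:A} and~\ref{thm:D} use the theorem of Mochizuki and Tsujimura, whereas Theorems~\ref{thm:B} and~\ref{thm:C} do not. None of the proofs depends on \cite{Car26}.

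\subsection*{Outline}

Section~\ref{sec:prelim} contains background and two extension results. Section~\ref{sec:detect} recovers a single fibration from the fundamental group, and Section~\ref{sec:acyclic} shows how to pass to its generic fibre. Theorem~\ref{thm:C} and Corollary~\ref{cor:top} are proved in Section~\ref{sec:towers}, Theorem~\ref{thm:B} in Section~\ref{sec:relative}, and Theorems~\ref{thm:D} and~\ref{thm:A} in Section~\ref{sec:absolute}. Section~\ref{sec:other} comments on other base fields.

\section{Preliminaries}\label{sec:prelim}

We gather here what is needed about curve groups, fibrations and towers. Fix a prime $\ell\in\Sigma$, put $\F=\Z/\ell$, and write $h^1$ for the dimension of $H^1(-,\F)$. Homomorphisms of profinite groups are continuous, and finite generation of such groups is meant topologically. Base points are suppressed. In characteristic zero, fundamental groups and \'etale cohomology do not change under extension of algebraically closed base fields, so they can be computed over $\CC$.

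\subsection{Curve groups}

For a smooth connected curve $C$ over an algebraically closed field, let $e(C)=-\chi(C)$. Then $h^1(C)$ equals $e(C)+1$ if $C$ is affine and $e(C)+2$ if $C$ is proper. The curve is hyperbolic exactly when $e(C)>0$. The following facts are standard; see \cite[\S1]{MTa08}, and \cite[\S1]{Moc07} for the cusps.

\begin{lemma}\label{lem:curve}
Let $C$ be a hyperbolic curve over an algebraically closed field, and let $S=\Delta_C$.
\begin{enumerate}
\item The group $S$ is finitely generated, torsion-free and centre-free, and it surjects onto $\Z_\ell$. The inertia groups of the cusps are infinite, and those of distinct cusps are not conjugate.
\item A finitely generated closed normal subgroup of $S$ is trivial or open.
\item The curve $C$ is $\Sigma$-aspherical. Hence every finite $\F[S]$-module $V$ has finite cohomology, with Euler characteristic $-e(C)\dim V$.
\end{enumerate}
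\end{lemma}

By (3), the number $e(S)=e(C)$ depends only on $S$. An open subgroup $S'$ of index $d$ is a curve group with $e(S')=d\,e(S)$.

\subsection{Fibrations over curves}\label{subsec:fib}

A \emph{fibration} is a surjective morphism $g:X\to C$ from a variety onto a smooth curve, with geometrically connected generic fibre. It induces a surjection $\Delta_X\to\Delta_C$.

Over $\CC$, a fibration is a topological fibre bundle over a dense Zariski open subset $C^0\subset C$. The group $\pitop(X)$ is the quotient of $\pitop(g^{-1}C^0)$ by the meridians of the components of the remaining fibres. Each such meridian maps to a positive power of a loop around a point of $C\setminus C^0$. Consequently:
\begin{itemize}
\item the image $N_g$ in $\pitop(X)$ of the fundamental group of a general fibre is finitely generated and normal;
\item $\pitop(X)/N_g$ is the orbifold fundamental group of $C$ with finitely many cone points, and the kernel of its map to $\pitop(C)$ is normally generated by elements of finite order.
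\end{itemize}

\begin{lemma}\label{lem:unique}
Let $g_1:X\to C_1$ and $g_2:X\to C_2$ be fibrations onto hyperbolic curves over $k$. If the maps $\Delta_X\to\Delta_{C_j}$ have the same kernel, then $g_2=v\circ g_1$ for a unique $k$-isomorphism $v:C_1\to C_2$.
\end{lemma}

\begin{proof}
A dominant morphism of varieties has open image on geometric fundamental groups, and $\Delta_{C_2}$ is infinite. So $g_2$ is constant on the general geometric fibres of $g_1$, and vice versa. The closure of the image of $(g_1,g_2)$ is therefore the graph of a birational map defined over $k$. This map extends to the smooth compactifications. It matches $C_1$ with $C_2$ because $g_1$ and $g_2$ are surjective.
\end{proof}

Our source of fibrations is the next theorem; see also \cite{ACM13}.

\begin{thm}[Arapura \cite{Ara97}]\label{thm:arapura}
Let $X$ be a complex variety. Every positive-dimensional irreducible component of the Zariski closed set
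\[
\mathcal V(X)=\{\chi\in\Hom(\pitop(X),\CC^*)\mid H^1(X,\CC_\chi)\neq0\}
\]
is a translate of $g^*\Hom(\pitop(C),\CC^*)$ for some fibration $g:X\to C$.
\end{thm}

\subsection{Homotopy sequences}

Let $Y\to B$ be a hyperbolic curve over a variety $B$ with function field $K$, and let $C$ be its generic fibre. By \cite[Prop.~2.4]{Hos14}, the sequence
\begin{equation}\label{eq:homotopy}
1\longrightarrow\pi_1(\overline C)\longrightarrow\pi_1(Y)\longrightarrow\pi_1(B)\longrightarrow1
\end{equation}
is exact, and the same holds with any geometric fibre in place of $\overline C$. Since pro-$\Sigma$ completion is right exact, so is $\Delta_C\to\Pi_Y\to\Pi_B\to1$. When the first arrow is injective, it follows that
\begin{equation}\label{eq:product}
\Pi_C=\Pi_Y\times_{\Pi_B}G_K .
\end{equation}
The map $G_K\to\pi_1(B)$ is surjective because $B$ is normal.

If $Y$ is a $\Sigma$-exact polycurve, then $\Delta_Y$ is an iterated extension of curve groups, and so is centre-free. Moreover $Y$ is $\Sigma$-aspherical. This follows from Lemma~\ref{lem:curve}(3) by induction, on comparing the Hochschild--Serre and Leray spectral sequences of $Y_i\to Y_{i-1}$.

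\subsection{Extending morphisms and curves}

The two statements of Proposition~\ref{prop:extend} below are variants of known results; compare \cite[Lem.~2.10]{Hos14} and \cite{Sti05}. We derive the forms we need from a single lemma.

\begin{lemma}\label{lem:extend}
Let $Z$ be a complex variety and let $\rho$ be a homomorphism from $\pi_1(Z)$ to a profinite group. Assume that
\begin{enumerate}
\item[(a)] every morphism $\PP^1\to Z$ is constant;
\item[(b)] every $\CC$-morphism $\Spec\CC(\!(t)\!)\to Z$ along which $\rho$ pulls back to the trivial homomorphism extends to $\Spec\CC[\![t]\!]$.
\end{enumerate}
Let $W^0$ be a dense open subset of a complex variety $W$, and let $h:W^0\to Z$ be a morphism such that $\rho\circ h_*$ factors through $\pi_1(W)$. Then $h$ extends to $W$.
\end{lemma}

\begin{proof}
Choose a projective closure $Z^+$ of $Z$, and let $\Gamma\subset W\times Z^+$ be the closure of the graph of $h$. Each closed point of $\Gamma$ is the centre of an arc $\Spec\CC[\![t]\!]\to\Gamma$ whose generic point lies over $W^0$. As $\Spec\CC[\![t]\!]$ is simply connected, $\rho$ is trivial along the punctured arc. By (b), the centre lies in $W\times Z$. Hence $\Gamma\subset W\times Z$.

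Now $\Gamma\to W$ is projective and birational, and $W$ is smooth. If it were not an isomorphism, one of its fibres would contain a complete rational curve \cite[Prop.~1.43]{Deb01}. This is excluded by (a).
\end{proof}

\begin{prop}\label{prop:extend}
Let $W$ be a variety over $k$ with function field $K$.
\begin{enumerate}
\item Let $h:W^0\to Z$ be a $k$-morphism from a dense open subset of $W$ to a $\Sigma$-exact polycurve. If $\pi_1(W^0)\to\Pi_Z$ factors through $\pi_1(W)$, then $h$ extends to $W$.
\item Let $C$ be a hyperbolic curve over $K$. If $G_K\to\Out(\Delta_C)$ factors through $\pi_1(W)$, then $C$ is the generic fibre of a hyperbolic curve over $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Whether a rational map is a morphism can be checked after base change to $\CC$.

(1) We verify (a) and (b) for $\rho:\pi_1(Z_\CC)\to\Delta_Z$, by induction along a $\Sigma$-exact tower $(Z_i)$ of length $n$. Condition (a) is clear. In (b), the projection of the punctured arc to $Z_{n-1}$ extends by induction. The arc then extends to a section of the compactified family of curves over $\CC[\![t]\!]$. Suppose that the section passes through a cusp of the closed fibre $C$. Then the fundamental group of the punctured arc maps onto an open subgroup of the inertia group of this cusp. That subgroup is nontrivial in $\Delta_C\subset\Delta_Z$, contrary to assumption. So the arc lies in $Z$.

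(2) Let $C$ have type $(g,r)$. By Lemma~\ref{lem:curve}(1), the outer action on $\Delta_C$ determines the action of $G_K$ on the cusps. It also determines the action on the first cohomology of the compactified curve with coefficients in $\Z/\ell^2$. Both actions thus become trivial over a connected finite \'etale Galois cover $W'\to W$. We obtain a rational map from $W'$ to the fine moduli scheme $\mathcal M$ of smooth curves of genus $g$ with $r$ ordered points and a level $\ell^2$ structure.

Each component $Z$ of $\mathcal M_\CC$ satisfies (a), since its universal cover is Teichm\"uller space, which is a bounded domain or a point. Let $\rho$ be the outer monodromy of the universal punctured curve on $\Delta_C$. Then (b) follows from the criterion of Oda and Tamagawa \cite[Thm.~5.3]{Tam97}: a hyperbolic curve over $\CC(\!(t)\!)$ has good reduction if the outer Galois action on its pro-$\ell$ geometric fundamental group is trivial. By Lemma~\ref{lem:extend}, the rational map is a morphism, so the base change of $C$ extends over $W'$.

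The Galois descent datum on the generic fibre extends over $W'$, because isomorphism schemes of stable pointed curves are finite and $W'$ is normal. It is effective because the log canonical bundle is relatively ample.
\end{proof}

\section{Profinite detection of fibrations}\label{sec:detect}

The aim of this section is to realise a curve group quotient of $\Delta_X$ by a fibration defined over the base field. Asphericity plays no role here.

\subsection{Homomorphisms onto curve groups}

The first lemma is the quasi-projective, pro-$\Sigma$ counterpart of the factorisation lemma in \cite[\S3.2]{HLPSV}.

\begin{lemma}\label{lem:factor}
Let $X$ be a complex variety and let $\psi:\Delta_X\to S$ be a surjection onto a curve group. Then there is a fibration $g:X\to C$ such that $\psi$ factors through $\Delta_X\to\Delta_C$.
\end{lemma}

\begin{proof}
The image of $\pitop(X)$ in $S$ is dense. We may therefore regard the continuous characters $S\to\CC^*$, all of which have finite order, as distinct characters of $\pitop(X)$. There are infinitely many of them, and we claim that they all lie in $\mathcal V(X)$.

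Let $\chi$ be such a character and put $A=S/\ker\chi$. Write $S=\Delta_D$ for a complex hyperbolic curve $D$, and let $X'\to X$ and $D'\to D$ be the connected $A$-covers defined by $\chi$. As $A$ acts freely on $D'$, the Hopf trace formula shows that $H_1(D',\Q)$ is the sum of $e(S)$ copies of the regular representation and one or two trivial ones. The map $\psi$ induces an $A$-equivariant surjection
\[
H_1(X',\Q)\otimes\Q_\ell\longrightarrow H_1(D',\Q)\otimes\Q_\ell .
\]
So $H_1(X',\Q)$ contains the regular representation. Every character of $A$ then occurs in $H^1(X',\CC)$, which proves the claim.

Some irreducible component of $\mathcal V(X)$ thus contains infinitely many characters $\chi_0,\chi_1,\dots$ of $S$. Let $g:X\to C$ be the fibration attached to it by Theorem~\ref{thm:arapura}. All the characters $\chi_j\chi_0^{-1}$ are trivial on $N_g$, so the closure of the image of $N_g$ has infinite index in $S$. This closure is finitely generated, and it is normal by density. By Lemma~\ref{lem:curve}(2) it is trivial. Since $S$ is torsion-free, \S\ref{subsec:fib} shows that $\pitop(X)\to S$ factors through $\pitop(C)$. Passing to pro-$\Sigma$ completions gives the result.
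\end{proof}

\subsection{Identifying the curve and its field of definition}

A finiteness condition on the kernel forces $S$ to be the whole fundamental group of the base.

\begin{prop}\label{prop:fibration}
Let $X$ be a variety over $k$ and let $R\subset\Delta_X$ be a closed normal subgroup of $\Pi_X$. Suppose that $S=\Delta_X/R$ is a curve group and that $H^1(R,\F)$ is finite. Then there is a fibration $g:X\to C$ onto a hyperbolic curve over $k$ such that $R=\ker(\Pi_X\to\Pi_C)$.
\end{prop}

\begin{proof}
Embed $k$ in $\CC$. Lemma~\ref{lem:factor} gives a fibration $g:X_\CC\to C$ and surjections $\Delta_X\to\Delta_C\to S$. We first show that the second one is an isomorphism.

Let $S'\subset S$ be open of index $d$, let $\Delta'$ be its preimage in $\Delta_X$, and let $C'\to C$ be the corresponding cover. The surjections $\Delta'\to\Delta_{C'}\to S'$ and the inflation-restriction sequence give
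\[
h^1(S')\leq h^1(C')\leq h^1(\Delta')\leq h^1(S')+h^1(R).
\]
Dividing by $d$ and letting $d$ tend to infinity, we find that $e(C)=e(S)$. In particular $C$ is hyperbolic. Write $S=\Delta_D$ for a hyperbolic curve $D$.

If $C$ were affine and $D$ proper, we would have $h^1(C)<h^1(S)$, which is impossible. Suppose that $C$ is proper of genus $\gamma\geq2$ and $D$ is affine. Then $H^2(S,\F)=0$, so $H^1(S,\F)$ is a totally isotropic subspace of dimension $2\gamma-1$ for the cup product on $H^1(C,\F)$. This is impossible too, as $2\gamma-1>\gamma$. Hence $C$ and $D$ are both affine or both proper, and so $\Delta_C$ and $S$ are abstractly isomorphic. Finitely generated profinite groups are Hopfian, so $\Delta_C\to S$ is an isomorphism.

It remains to descend $g$ to $k$. An element $\sigma\in\Aut(\CC/k)$ acts on the normal subgroups of $\Delta_X$ through its image in $G_k$, and it fixes $R$. So the conjugate fibration $g^\sigma$ also has kernel $R$. By Lemma~\ref{lem:unique}, it differs from $g$ by an isomorphism of the base. Let $C^+$ be the smooth compactification of $C$ and let $E=C^+\setminus C$. It follows that the subspace
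\[
g^*H^0\bigl(C^+,\omega_{C^+}(E)^{\otimes3}\bigr)\subset H^0(X,\Sym^3\Omega^1_{X/k})\otimes_k\CC
\]
is stable under $\Aut(\CC/k)$. The fixed field of this group is $k$, so the subspace has a basis $s_0,\dots,s_m$ defined over $k$. The map $[s_0:\dots:s_m]$ is then defined over $k$. As $\omega_{C^+}(E)^{\otimes3}$ is very ample, this map is $g$ followed by an embedding of $C$ in $\PP^m$. Its image is the required model of $C$ over $k$.
\end{proof}

\section{Acyclic homomorphisms}\label{sec:acyclic}

This section provides the cohomological input for Theorem~\ref{thm:C}. The underlying principle is that a degenerate fibre contributes infinitely much cohomology over the universal cover of the base. Topological forms of it appear in \cite{Kap98,DPS09,LMW22}. We need a version that involves only finite covers, and we obtain it by comparing two Euler characteristics. We write $D^b_c(-,\F)$ for the bounded derived category of constructible \'etale sheaves and $\mathbb D$ for Verdier duality. Tate twists are ignored.

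\subsection{Sheaves on a hyperbolic curve}

Let $C$ be a hyperbolic curve over an algebraically closed field. Let $\widetilde C$ be the inverse limit of the covers $C'\to C$ defined by the open normal subgroups of $\Delta_C$, so that $H^i(\widetilde C,-)=\varinjlim H^i(C',-)$.

\begin{lemma}\label{lem:sheaf}
Let $\cK\in D^b_c(C,\F)$, and suppose that $H^i(\widetilde C,\cK)$ is finite for all $i$. Then the map $H^i(\widetilde C,\cK)\to\cH^i(\cK)_c$ is bijective for all $i$ and all geometric points $c$ of $\widetilde C$.
\end{lemma}

\begin{proof}
We first check that $H^a(\widetilde C,\cF)=0$ for $a\geq2$ and every constructible sheaf $\cF$. Only the case where $C$ is proper and $a=2$ needs an argument. Let $U\subset C$ be a dense open subset on which $\cF$ is locally constant, and let $U'$ be its preimage in $C'$. Then $H^2(C',\cF)=H^2_c(U',\cF)$ is dual to $H^0(U',\cF^\vee)$. The latter spaces increase with $C'$ and have bounded dimension, so they stabilise. From then on, the transition maps on $H^2$ are dual to multiplication by the degree of the cover. Every $C'$ has a further cover in the system of degree divisible by $\ell$, so the limit vanishes.

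The hypercohomology spectral sequence therefore reduces to exact sequences
\begin{equation}\label{eq:two}
0\to H^1(\widetilde C,\cH^{i-1}(\cK))\to H^i(\widetilde C,\cK)\to H^0(\widetilde C,\cH^i(\cK))\to0 .
\end{equation}
Let $\cF$ be one of the sheaves $\cH^i(\cK)$, of generic rank $r$, and put $V^a=H^a(\widetilde C,\cF)$. By \eqref{eq:two}, $V^0$ and $V^1$ are finite.

A nonzero section of $\cF$ supported at a point would give $d$ independent sections on a cover of degree $d$. As $V^0$ is finite, there is no such section. Hence each stalk of $\cF$ injects into the generic stalk, and $V^0$ injects into each stalk. In particular,
\[
\dim V^0\leq\dim\cF_c\leq r .
\]

Put $e=e(C)$. The spectral sequence $H^a(\Delta_C,V^b)\Rightarrow H^{a+b}(C,\cF)$ and Lemma~\ref{lem:curve}(3) give
\[
\chi(C,\cF)=-e\,(\dim V^0-\dim V^1).
\]
On the other hand, in characteristic zero
\[
\chi(C,\cF)=-e\,r-\sum_c(r-\dim\cF_c),
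\]
where $c$ runs over the closed points of $C$. Subtracting, we obtain
\[
e\,(r-\dim V^0)+e\dim V^1+\sum_c(r-\dim\cF_c)=0 .
\]
Every term is nonnegative and $e>0$. Thus $V^1=0$, and $V^0\to\cF_c$ is bijective for all $c$. The lemma now follows from \eqref{eq:two}.
\end{proof}

\subsection{Passing to the generic fibre}

The property that survives our induction is the following.

\begin{defn}
Let $X$ be a variety and $G$ a pro-$\Sigma$ group. A homomorphism $\phi:\Delta_X\to G$ is \emph{acyclic} if $H^i(G,M)\to H^i(\overline X,M)$ is bijective for all $i$ and all finite $\F[G]$-modules $M$.
\end{defn}

For an open subgroup $H\subset G$, let $X_H\to\overline X$ be the cover defined by the $\Delta_X$-set $G/H$. If $\phi$ is acyclic, then Shapiro's lemma shows that $H^i(H,M)\to H^i(X_H,M)$ is bijective as well. In particular each $X_H$ is connected, so $\phi$ is surjective.

Conversely, it is enough to test acyclicity on the modules $\F[G/H]$, with $H$ in a basis of open normal subgroups. Indeed, $\varinjlim_H H^i(X_H,\F)$ is then $\F$ for $i=0$ and zero for $i>0$. The Hochschild--Serre spectral sequence of $\varprojlim X_H\to\overline X$ gives the comparison for every $M$.

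\begin{prop}\label{prop:step}
Let $X$ be a variety over $k$ and let $\phi:\Delta_X\to G$ be acyclic. Let $N\subset G$ be a closed normal subgroup such that
\begin{itemize}
\item $G/N$ is a curve group;
\item $H^i(N,M)$ is finite for all $i$ and all finite $\F[N]$-modules $M$;
\item $R=\phi^{-1}(N)$ is normal in $\Pi_X$.
\end{itemize}
Then there is a fibration $g:X\to C$ onto a hyperbolic curve over $k$ with $R=\ker(\Pi_X\to\Pi_C)$. If $F$ is its generic fibre, then the induced map $\Delta_F\to N$ is acyclic.
\end{prop}

\begin{proof}
Let $H$ run over the open normal subgroups of $G$ containing $N$. For every finite $\F[G]$-module $M$,
\begin{equation}\label{eq:limit}
\varinjlim_H H^i(X_H,M)=\varinjlim_H H^i(H,M)=H^i(N,M),
\end{equation}
and this group is finite. For $i=1$ and $M=\F$, the left-hand side is $H^1(R,\F)$. So Proposition~\ref{prop:fibration} provides $g$, with $\Delta_C=G/N$.

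Now work over $\bar k$ and put $\cK=Rg_*M$. The covers $X_H$ in \eqref{eq:limit} are the pullbacks of the covers that make up $\widetilde C$. Hence $H^i(\widetilde C,\cK)=H^i(N,M)$ is finite. The stalk of $\cH^i(\cK)$ at the geometric generic point is $H^i(\overline F,M)$. By Lemma~\ref{lem:sheaf}, the natural map
\[
H^i(N,M)\longrightarrow H^i(\overline F,M)
\]
is bijective for every finite $\F[G]$-module $M$.

Finally, let $H$ be any open normal subgroup of $G$. As an $N$-module, $\F[G/H]$ is a direct sum of copies of $\F[N/(N\cap H)]$. So the comparison map is bijective for the latter module. The groups $N\cap H$ form a basis of open normal subgroups of $N$, and therefore $\Delta_F\to N$ is acyclic.
\end{proof}

\subsection{Sheaves on a polycurve}

Proposition~\ref{prop:step} only controls generic fibres. The next lemma will give control of all fibres at the end of the construction.

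\begin{lemma}\label{lem:conservative}
Let $Y$ be a $\Sigma$-exact polycurve over an algebraically closed field, and let $\cL\in D^b_c(Y,\F)$. If $R\Gamma_c(Y,\cL\otimes M)=0$ for all finite $\F[\Delta_Y]$-modules $M$, then $\cL=0$.
\end{lemma}

\begin{proof}
We induct on $\dim Y$, the case of a point being trivial. Let $q:Y\to B$ be the top arrow of a $\Sigma$-exact tower. By the projection formula, each complex $Rq_!(\cL\otimes M)$ satisfies the hypothesis on $B$, and so vanishes. By base change, $R\Gamma_c(C,\cL|_C\otimes M)=0$ for every closed fibre $C$ of $q$.

Take $M=\F[\Delta_Y/H]$ with $H$ open and normal. Since $\Delta_C$ injects into $\Delta_Y$, we find that $R\Gamma_c(C',\cL|_C)=0$ for a cofinal family of the covers $C'$ making up $\widetilde C$. By duality, $H^i(\widetilde C,\mathbb D(\cL|_C))=0$ for all $i$. Lemma~\ref{lem:sheaf} gives $\mathbb D(\cL|_C)=0$, and so $\cL|_C=0$. As $C$ was arbitrary, $\cL=0$.
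\end{proof}

\begin{corollary}\label{cor:iso}
Let $f:X\to Y$ be a $k$-morphism from a $\Sigma$-aspherical variety to a $\Sigma$-exact polycurve, inducing an isomorphism $\Delta_X\to\Delta_Y$. If $\dim X=\dim Y$, or if $X$ is proper, then $f$ is an isomorphism.
\end{corollary}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $\cK$ be the cone of $\F\to Rf_*\F$. Both varieties are $\Sigma$-aspherical, so $R\Gamma(Y,\cK\otimes M)=0$ for every finite $\F[\Delta_Y]$-module $M$. Lemma~\ref{lem:conservative} applies to $\mathbb D\cK$ and shows that $Rf_*\F\cong\F$. Dualising, and using that $X$ and $Y$ are smooth, we get
\[
Rf_!\F\cong\F[-2m],\qquad m=\dim X-\dim Y .
\]
If $X$ is proper then $Rf_!=Rf_*$, so $m=0$ under either hypothesis.

Each closed fibre of $f$ therefore has the compactly supported cohomology of a point. A nonempty scheme of finite type and dimension $d$ has $H^{2d}_c\neq0$, so each closed fibre consists of exactly one point. In characteristic zero, a bijective morphism of smooth varieties is an isomorphism by Zariski's main theorem.
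\end{proof}

\section{Profinite recognition of towers}\label{sec:towers}

We now combine the previous two sections to prove Theorem~\ref{thm:C}, which we restate for convenience.

\begin{thmC}
Let $X$ be a $\Sigma$-aspherical variety over $k$, and let
\[
\Delta_X=N_0\supset N_1\supset\cdots\supset N_n=1
\]
be closed normal subgroups of $\Pi_X$ such that each $N_i/N_{i+1}$ is a curve group. Then there are a $\Sigma$-exact tower $X_n\to\cdots\to X_0=\Spec k$ and a dominant morphism $f:X\to X_n$ such that each map $\Pi_X\to\Pi_{X_i}$ is surjective with kernel $N_i$. If $\dim X\leq n$, or if $X$ is proper, then $f$ is an isomorphism.
\end{thmC}

\begin{proof}
We construct by induction a $\Sigma$-exact tower $X_i\to\cdots\to X_0$ and compatible dominant morphisms $f_i:X\to X_i$ such that
\begin{enumerate}
\item[(i)] $f_i$ induces an isomorphism $\Pi_X/N_i\to\Pi_{X_i}$;
\item[(ii)] the generic fibre $F_i$ of $f_i$ is geometrically connected, and $\Delta_{F_i}\to N_i$ is acyclic.
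\end{enumerate}
For $i=0$, condition (ii) follows from the asphericity of $X$. Suppose that $f_i$ has been constructed for some $i<n$. Write $B=X_i$, $K=k(B)$ and $F=F_i$. By generic smoothness, $F$ is a variety over $K$.

\smallskip
\emph{Step 1: a curve over $K$.} The map $\pi_1(F)\to\pi_1(X)$ is surjective, since $X$ is normal and $F$ contains its generic point. It induces a surjection $\Pi_F\to\Pi_X$. Hence the preimage $R$ of $N_{i+1}$ in $\Delta_F$ is normal in $\Pi_F$. The group $N_{i+1}$ is an iterated extension of curve groups, so its cohomology with finite $\F$-coefficients is finite.

Proposition~\ref{prop:step} now gives a fibration $g:F\to C$ onto a hyperbolic curve over $K$ with $\Pi_C=\Pi_F/R$. We obtain a surjection
\[
\theta:\Pi_C\longrightarrow\Pi_X/N_{i+1}.
\]
It maps $\Delta_C$ isomorphically onto $N_i/N_{i+1}$, and it lies over the natural map $G_K\to\Pi_B=\Pi_X/N_i$.

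\smallskip
\emph{Step 2: a curve over $B$.} By Step 1, the outer action of $G_K$ on $\Delta_C$ factors through $\Pi_B$, and hence through $\pi_1(B)$. By Proposition~\ref{prop:extend}(2), $C$ is the generic fibre of a hyperbolic curve $X_{i+1}\to B$.

\smallskip
\emph{Step 3: its fundamental group.} Push out the sequence \eqref{eq:homotopy} for $X_{i+1}\to B$ along $\pi_1(\overline C)\to\Delta_C$. This gives a quotient $E$ of $\pi_1(X_{i+1})$ that is an extension of $\pi_1(B)$ by $\Delta_C$. As $\Delta_C$ is centre-free, any extension of a group $Q$ by $\Delta_C$ is canonically the fibre product
\[
\Aut(\Delta_C)\times_{\Out(\Delta_C)}Q .
\]
Apply this to $\Pi_C$, $E$ and $\Pi_X/N_{i+1}$, whose quotients are related by the surjections $G_K\to\pi_1(B)\to\Pi_B$. The three outer actions are compatible, because they agree on $G_K$. So $\theta$ factors through $E$.

The resulting surjection $\pi_1(X_{i+1})\to\Pi_X/N_{i+1}$ factors through $\Pi_{X_{i+1}}$, since $\Delta_X/N_{i+1}$ is pro-$\Sigma$. In the exact sequence
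\[
\Delta_C\longrightarrow\Pi_{X_{i+1}}\longrightarrow\Pi_B\longrightarrow1,
\]
the first group maps isomorphically onto $N_i/N_{i+1}$ and the last onto $\Pi_X/N_i$. It follows that the extended tower is $\Sigma$-exact and that $\Pi_{X_{i+1}}\cong\Pi_X/N_{i+1}$.

\smallskip
\emph{Step 4: the morphism.} The map $g$ spreads out to a $B$-morphism $X^0\to X_{i+1}$ on a dense open subset $X^0\subset X$ containing $F$. By construction, the induced map $\pi_1(X^0)\to\Pi_{X_{i+1}}=\Pi_X/N_{i+1}$ is the natural one, and so it factors through $\pi_1(X)$. By Proposition~\ref{prop:extend}(1), the morphism extends to $f_{i+1}:X\to X_{i+1}$. Condition (i) holds by Step 3. The generic fibre of $f_{i+1}$ is that of $g$, so (ii) holds by Proposition~\ref{prop:step}.

\smallskip
This completes the induction, and we take $f=f_n$. As $f$ is dominant, $\dim X\geq n$. The last assertion is then Corollary~\ref{cor:iso}.
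\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
A tower is an iterated topological fibre bundle with aspherical fibres, so the conditions are necessary. Conversely, let $\Gamma=\Gamma_0\supset\cdots\supset\Gamma_n=1$ be the given series in $\Gamma=\pitop(X)$, and let $\Sigma$ be the set of all primes. By induction and \cite[I.2.6, Exercises]{Ser97}, each $\Gamma/\Gamma_i$ is good in the sense of Serre, and the kernel of $\widehat{\Gamma/\Gamma_{i+1}}\to\widehat{\Gamma/\Gamma_i}$ is the curve group $\widehat{\Gamma_i/\Gamma_{i+1}}$. Since $\Gamma$ is good and $X(\CC)$ is a $K(\Gamma,1)$, the variety $X$ is aspherical. Now apply Theorem~\ref{thm:C} to the kernels of the maps $\widehat\Gamma\to\widehat{\Gamma/\Gamma_i}$.
\end{proof}

\section{The relative conjecture}\label{sec:relative}

Theorem~\ref{thm:C} puts matching towers on the two varieties, and it remains to compare them one curve at a time. The only arithmetic input in this section is the following theorem. Its essential case is $\Sigma=\{p\}$, from which the others follow by the usual passage to finite \'etale covers.

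\begin{thm}[Mochizuki {\cite[Thm.~4.12]{Moc03}}]\label{thm:moc}
Let $K$ be a generalised sub-$p$-adic field with $p\in\Sigma$, and let $C$ and $C'$ be hyperbolic curves over $K$. Then
\[
\Isom_K(C,C')\longrightarrow\Isom_{G_K}(\Pi_C,\Pi_{C'})/\Delta_{C'}
\]
is bijective.
\end{thm}

A generalised sub-$p$-adic field embeds in $\CC$, and the function field of any variety over it is again generalised sub-$p$-adic.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix a $\Sigma$-exact tower $(Y_i)$ on $Y$, and let $n=\dim Y$.

We begin with surjectivity. Let $\alpha:\Pi_X\to\Pi_Y$ be an isomorphism over $G_k$, and let $N_i$ be the kernel of its composite with $\Pi_Y\to\Pi_{Y_i}$. By Theorem~\ref{thm:C}, the variety $X$ has a $\Sigma$-exact tower $(X_i)$ such that $\alpha$ induces isomorphisms $\alpha_i:\Pi_{X_i}\to\Pi_{Y_i}$. We show by induction that each $\alpha_i$ comes from a $k$-isomorphism $X_i\to Y_i$. This is clear for $i=0$.

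Suppose that it holds for some $i<n$, and identify $X_i$ with $B=Y_i$. After conjugating $\alpha$ by an element of $\Delta_Y$, we may assume that $\alpha_{i+1}$ is an isomorphism over $\Pi_B$. Let $C$ and $C'$ be the generic fibres of $X_{i+1}$ and $Y_{i+1}$ over $K=k(B)$. By \eqref{eq:product}, $\alpha_{i+1}$ lifts to an isomorphism $\Pi_C\to\Pi_{C'}$ over $G_K$. By Theorem~\ref{thm:moc}, this lift comes from a $K$-isomorphism $v:C\to C'$.

View $v$ and $v^{-1}$ as rational maps between $X_{i+1}$ and $Y_{i+1}$. On fundamental groups they are compatible with $\alpha_{i+1}$ and its inverse, so both are morphisms by Proposition~\ref{prop:extend}(1). The resulting isomorphism induces $\alpha_{i+1}$, because $\Pi_C\to\Pi_{X_{i+1}}$ is surjective. This completes the induction.

For injectivity, let $u$ be a $k$-automorphism of $Y$ that acts on $\Pi_Y$ as conjugation by an element of $\Delta_Y$. We show by induction that $u$ is an automorphism over $Y_i$ for every $i$; the case $i=n$ says that $u$ is the identity. Suppose that $u$ is an automorphism over $B=Y_i$, where $i<n$. Let $F$ and $C$ be the generic fibres of $Y$ and $Y_{i+1}$ over $K=k(B)$.

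Then $u$ induces an automorphism $u_*$ of $\Pi_F$ over $G_K$. It covers an automorphism of $\Pi_Y$ over $\Pi_B$, which is conjugation by some $\delta\in\Delta_Y$. The image of $\delta$ in $\Delta_B$ is central, and hence trivial. So the image of $\delta$ in $\Pi_{Y_{i+1}}$ lies in $\Delta_C$.

The kernel of $\Delta_F\to\Delta_C\subset\Pi_{Y_{i+1}}$ is stable under $u_*$. By Lemma~\ref{lem:unique}, $u$ descends to a $K$-automorphism $v$ of $C$. By \eqref{eq:product}, $v$ acts on $\Pi_C$ as conjugation by an element of $\Delta_C$. Theorem~\ref{thm:moc} shows that $v$ is the identity, so $u$ is an automorphism over $Y_{i+1}$.

The last sentence of the theorem follows by exchanging $X$ and $Y$ if necessary.
\end{proof}

\section{The absolute conjecture}\label{sec:absolute}

In this section $\Sigma$ is the set of all primes, so that $\Pi_X=\pi_1(X)$. We first recover the base field, and then deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B}.

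\subsection{Results over local fields}

We use three known results.

\begin{thm}\label{thm:local}
Let $k$ and $k'$ be local fields.
\begin{enumerate}
\item Every open subgroup of $G_{\Q_p}$ has trivial centraliser \cite[Lem.~15.8]{Moc99}.
\item If $X$ and $Y$ are varieties over $k$ and $k'$, then every isomorphism $\Pi_X\to\Pi_Y$ maps $\Delta_X$ onto $\Delta_Y$ \cite[Cor.~2.8(ii)]{Moc12}.
\item If $C$ and $C'$ are hyperbolic curves over $k$ and $k'$, then every isomorphism $\Pi_C\to\Pi_{C'}$ is induced, up to an inner automorphism, by an isomorphism of schemes \cite[Thm.~D]{MTs23}.
\end{enumerate}
\end{thm}

An isomorphism of schemes between two varieties always induces an isomorphism of their base fields. Indeed, a nonconstant regular function $h$ omits only finitely many values, so $h-m$ is a nonzero nonunit for some integer $m$. The base field is therefore the largest subfield of the ring of regular functions.

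\subsection{Recovering the base field}

We recall the statement to be proved.

\begin{thmD}
Let $X$ and $Y$ be varieties over local fields $k$ and $k'$. Suppose that some connected finite \'etale cover of $\overline Y$ has a nonconstant morphism to a hyperbolic curve. Then every isomorphism $\pi_1(X)\to\pi_1(Y)$ lies over an isomorphism $G_k\to G_{k'}$ that is induced by a field isomorphism $\bar k\to\bar k'$ taking $k$ onto $k'$.
\end{thmD}

\begin{proof}
Let $\alpha:\Pi_X\to\Pi_Y$ be an isomorphism. By Theorem~\ref{thm:local}(2), it lies over an isomorphism $\bar\alpha:G_k\to G_{k'}$. We claim that there is a field isomorphism $\tau:\bar k\to\bar k'$, taking some finite extension of $k$ onto a finite extension of $k'$, such that
\begin{equation}\label{eq:tau}
\bar\alpha(\sigma)=\tau\sigma\tau^{-1}
\end{equation}
for all $\sigma$ in an open subgroup of $G_k$.

To prove the claim, we may replace $X$ and $Y$ by connected finite \'etale covers that correspond under $\alpha$. This includes finite extensions of the base fields. By hypothesis and Stein factorisation, we may thus assume that $Y$ has a fibration over a hyperbolic curve, with a general fibre $F$ lying over a $k'$-point.

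Let $R$ be the image of $\Delta_F$ in $\Delta_Y$. By \S\ref{subsec:fib}, it is finitely generated and normal in $\Delta_Y$. It is also normalised by the image of $\Pi_F$, which surjects onto $G_{k'}$. So $R$ is normal in $\Pi_Y$. Moreover, $\Delta_Y/R$ is the profinite completion of a hyperbolic orbifold group. Such a group has a torsion-free subgroup of finite index, so an open subgroup of $\Delta_Y/R$ is a curve group. After passing to an open subgroup of $\Pi_Y$ containing $R$, we may assume that $\Delta_Y/R$ is itself a curve group.

Apply Proposition~\ref{prop:fibration} to $\alpha^{-1}(R)$ and to $R$. It gives hyperbolic curves $C$ over $k$ and $C'$ over $k'$ such that $\alpha$ induces an isomorphism $\Pi_C\to\Pi_{C'}$ over $\bar\alpha$. By Theorem~\ref{thm:local}(3), this comes from an isomorphism of schemes, and hence lies over an isomorphism of base fields. The inner automorphism can be absorbed in the choice of the extension $\tau$ to algebraic closures. The claim follows.

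We return to the original fields. An isomorphism of local fields is continuous, so both fields have the same residue characteristic $p$ and $\tau$ is $\Q_p$-linear. The two sides of \eqref{eq:tau} define homomorphisms $G_k\to\Gal(\bar k'/\Q_p)$ that agree on an open normal subgroup $H$. For any $\sigma\in G_k$, the element $\bar\alpha(\sigma)^{-1}\tau\sigma\tau^{-1}$ therefore centralises the open subgroup $\bar\alpha(H)$. It is trivial by Theorem~\ref{thm:local}(1). So \eqref{eq:tau} holds on all of $G_k$, and taking fixed fields gives $\tau(k)=k'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Let $k$ and $k'$ be the base fields of $X$ and $Y$, and let $\alpha:\Pi_X\to\Pi_Y$ be an isomorphism. As $n\geq1$, the variety $Y$ maps onto a hyperbolic curve. By Theorem~\ref{thm:D}, we can identify $k$ with $k'$ so that $\alpha$ becomes an isomorphism over $G_k$. By Theorem~\ref{thm:B}, it comes from an isomorphism $X\to Y$. This proves surjectivity.

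For injectivity, let $u$ be an automorphism of the scheme $Y$ that induces an inner automorphism of $\Pi_Y$. Extend its action on $k'$ to an element $\tau\in\Gal(\bar k'/\Q_p)$. Conjugation by $\tau$ is an inner automorphism of $G_{k'}$, so $\tau\in G_{k'}$ by Theorem~\ref{thm:local}(1). Thus $u$ is a $k'$-automorphism. It then acts on $\Pi_Y$ over $G_{k'}$, as conjugation by an element whose image in $G_{k'}$ is central and hence trivial. By Theorem~\ref{thm:B}, $u$ is the identity.

For two polycurves, we may exchange $X$ and $Y$ to arrange that $\dim X\leq\dim Y$. \qed

\section{Other base fields}\label{sec:other}

The proof of Theorem~\ref{thm:B} uses nothing about $k$ except that it embeds in $\CC$ and that the conclusion of Theorem~\ref{thm:moc} holds over its finitely generated extensions. Any further class of such fields over which curves are shown to be anabelian will therefore give the same result for polycurves.

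Our methods do not reach positive characteristic. There generic fibres need not be smooth, and Lemma~\ref{lem:factor} rests on Hodge theory through Theorem~\ref{thm:arapura}. A first step would be to answer the following.

\begin{question}
Does Lemma~\ref{lem:factor} hold for smooth quasi-projective varieties over an algebraically closed field of characteristic $p\notin\Sigma$?
\end{question}

\begin{thebibliography}{HLPSV}

\bibitem[Ara97]{Ara97} D.~Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem[ACM13]{ACM13} E.~Artal Bartolo, J.~I. Cogolludo-Agust\'in and D.~Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. \textbf{17} (2013), 273--309.

\bibitem[Car26]{Car26} M.~Carlson, \emph{Elementary anabelian varieties are anabelian}, arXiv:2604.24898.

\bibitem[Cat03]{Cat03} F.~Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), suppl., S13--S27.

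\bibitem[Deb01]{Deb01} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[DPS09]{DPS09} A.~Dimca, \c{S}.~Papadima and A.~I. Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. \textbf{629} (2009), 89--105.

\bibitem[vDdB21]{vDdB21} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. \textbf{170} (2021).

\bibitem[Gro97]{Gro97} A.~Grothendieck, \emph{Brief an G.~Faltings}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. \textbf{242}, Cambridge Univ. Press, 1997, 49--58.

\bibitem[Hil00]{Hil00} J.~A. Hillman, \emph{Complex surfaces which are fibre bundles}, Topology Appl. \textbf{100} (2000), 187--191.

\bibitem[Hos14]{Hos14} Y.~Hoshi, \emph{The Grothendieck conjecture for hyperbolic polycurves of lower dimension}, J. Math. Sci. Univ. Tokyo \textbf{21} (2014), 153--219.

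\bibitem[Hos20]{Hos20} Y.~Hoshi, \emph{A note on an anabelian open basis for a smooth variety}, Tohoku Math. J. \textbf{72} (2020).

\bibitem[Hos22]{Hos22} Y.~Hoshi, \emph{The absolute anabelian geometry of quasi-tripods}, Kyoto J. Math. \textbf{62} (2022).

\bibitem[HLPSV]{HLPSV} S.~Hughes, C.~Llosa Isenrich, P.~Py, M.~Stover and S.~Vidussi, \emph{Profinite rigidity of K\"ahler groups: Riemann surfaces and subdirect products}, Adv. Math. (2026); arXiv preprint, January 2025.

\bibitem[JR79]{JR79} M.~Jarden and J.~Ritter, \emph{On the characterization of local fields by their absolute Galois groups}, J. Number Theory \textbf{11} (1979), 1--13.

\bibitem[Kap98]{Kap98} M.~Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, preprint, 1998.

\bibitem[Kot99]{Kot99} D.~Kotschick, \emph{On regularly fibered complex surfaces}, Geom. Topol. Monogr. \textbf{2} (1999), 291--298.

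\bibitem[LMW22]{LMW22} Y.~Liu, L.~Maxim and B.~Wang, \emph{Non-abelian Mellin transformations and applications}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. \textbf{138} (1999), 319--423.

\bibitem[Moc03]{Moc03} S.~Mochizuki, \emph{Topics surrounding the anabelian geometry of hyperbolic curves}, in Galois groups and fundamental groups, MSRI Publ. \textbf{41}, Cambridge Univ. Press, 2003, 119--165.

\bibitem[Moc07]{Moc07} S.~Mochizuki, \emph{A combinatorial version of the Grothendieck conjecture}, Tohoku Math. J. \textbf{59} (2007), 455--479.

\bibitem[Moc12]{Moc12} S.~Mochizuki, \emph{Topics in absolute anabelian geometry I: generalities}, J. Math. Sci. Univ. Tokyo \textbf{19} (2012), 139--242.

\bibitem[MTa08]{MTa08} S.~Mochizuki and A.~Tamagawa, \emph{The algebraic and anabelian geometry of configuration spaces}, Hokkaido Math. J. \textbf{37} (2008), 75--131.

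\bibitem[MTs23]{MTs23} S.~Mochizuki and S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint 1974, 2023.

\bibitem[Nag24]{Nag24} I.~Nagamachi, \emph{Topics in the Grothendieck conjecture for hyperbolic polycurves of dimension 2}, Osaka J. Math. \textbf{61} (2024), 91--105.

\bibitem[Saw18]{Saw18} K.~Sawada, \emph{Pro-$p$ Grothendieck conjecture for hyperbolic polycurves}, Publ. Res. Inst. Math. Sci. \textbf{54} (2018), 781--853.

\bibitem[SS16]{SS16} A.~Schmidt and J.~Stix, \emph{Anabelian geometry with \'etale homotopy types}, Ann. of Math. \textbf{184} (2016), 817--868.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sti05]{Sti05} J.~Stix, \emph{A monodromy criterion for extending curves}, Int. Math. Res. Not. (2005), no.~29, 1787--1802.

\bibitem[Suc26]{Suc26} A.~I. Suciu, \emph{Profinite completions and cohomology jump loci}, arXiv:2609.38675.

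\bibitem[Tam97]{Tam97} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997), 135--194.

\end{thebibliography}

\end{document}
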